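\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Instantaneous Collapse of Corners in Vortex Patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine what happens to a corner of a vortex patch immediately after the initial time, for the Euler equations in $\RR^2$ and without symmetry assumptions. If the opening angle is not a multiple of $\pi/2$, it jumps to the nearest multiple of $\pi$. In particular, obtuse corners become flat. This completes the proof of a conjecture from the numerical literature, whose acute case is due to Elgindi and Jo. Right angles do not persist either, as soon as an explicit integral of the initial vorticity is nonzero, and the sign of this integral decides between a cusp and a flat point. For a rectangle with unequal sides, two corners become cusps and two become flat. For the square the integral vanishes, and we prove that all four corners become flat. The method also covers split corners, at which the vorticity has different limits in several sectors.
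\end{abstract}

\section{Introduction}
A vortex patch is a solution of the planar Euler equations whose vorticity is the indicator function of a moving bounded set. Patches exist for all time by the theorem of Yudovich \cite{Yud63}, and a $C^{1,\mu}$ boundary remains $C^{1,\mu}$ by the theorems of Chemin \cite{Che93} and of Bertozzi and Constantin \cite{BC93}. At a corner the velocity is not Lipschitz. Danchin showed that the boundary stays smooth away from the transported tip \cite{Dan97} and that cusps propagate \cite{Dan00}. These results leave open the shape that a corner takes for $t>0$.

The computations of Cohen and Danchin \cite{CD00} and of Carrillo and Soler \cite{CS00} led to the conjecture that an acute corner instantly becomes a cusp and an obtuse corner instantly becomes flat, so that only a right angle might survive. Elgindi and Jeong \cite{EJ23} proved that corners persist when they are arranged with rotational symmetry of order at least three. They also proved that an isolated acute or obtuse corner, and a generic right angle, cannot evolve continuously as a corner, and they formally derived a model for the dynamics in the variable $t\log(1/r)$. Using this model, Elgindi and Jo \cite{EJo25} proved that acute corners instantly become cusps. Right angles also arise in uniformly rotating patches; see Huang, Tong and Zheng \cite{HTZ26}.

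To our knowledge, the shape taken by an isolated obtuse corner, or by an unstable right angle, has not been determined. Each case has its own difficulty. Near a cusp the patch has vanishing density, and a centrally symmetric pair of obtuse corners has an acute complement. A single obtuse corner has neither feature. It keeps density close to $1/2$, and the strain at its tip is finite only if the contributions of its two sides cancel summably over all scales. A right angle is an equilibrium of the model, so its fate depends on terms that the model discards.

We state our results using the notion of a split corner, introduced by Ruff and Xiao \cite{RX26} in scattering theory. They decompose a source into sectors, add up the leading contributions of the sectors, and obtain a single coefficient which forces radiation unless it vanishes. For the Euler equations the same sum is the strain produced per logarithmic scale. (This role of the second angular moment is well known in fluid dynamics \cite{KS14,Elg16,EJ23}.) We regard the vorticity, at each time and each scale, as a split corner with moving sides. The sum vanishes when all sides lie on one line, whatever the values in the sectors. Our main estimate shows that these nonadmissible configurations trap the solution at all smaller scales.

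We first treat oblique corners. We prove that the opening angle of a patch jumps to the nearest multiple of $\pi$, that the two sides have tangents at the tip, and that the velocity becomes Lipschitz at the tip with constant $C/t$. The same holds for admissible split corners whose sides are tangent to two oblique lines, and for an open set of split corners with any number of sectors.

We then turn to right angles. The strain exerted by the rest of the patch perturbs the equilibrium slightly, and the perturbation grows to order one at distances $r$ from the tip with $\log(1/r)\asymp t^{-1}\log(1/t)$. We follow this growth and identify the resulting angle. In particular, no rectangle keeps any of its corners. All our results concern a time interval $0<t\le t_0$, and we make no claim about later times.

Section~\ref{sec:oblique} contains the trapping estimate and the results on oblique corners. Section~\ref{sec:right} is devoted to right angles.

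\section{Oblique Corners}\label{sec:oblique}
Identify $\RR^2$ with $\mathbb C$ and consider the Euler equations
\begin{equation}\label{eq:euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad
u(t,z)=\frac{i}{2\pi}\int\frac{\omega(t,\zeta)}{\bar z-\bar\zeta}\,dA(\zeta),
\end{equation}
with bounded and compactly supported initial vorticity $\omega_0$. By \cite{Yud63} there is a unique global weak solution with bounded, compactly supported vorticity. The velocity is bounded and continuous, it generates a flow of area preserving homeomorphisms $\Phi_t$, and $\omega(t,\Phi_t(z))=\omega_0(z)$.

The next definition adapts that of \cite{RX26}. We allow curved sides, and we count the exterior of a patch as a sector.

\begin{dfn}\label{dfn:split}
We say that $\omega_0$ has a \textit{split corner} at $0$ if there are an integer $n\ge2$, constants $C,\mu>0$, increasing angles $\theta_j$, real numbers $p_j$ and continuous functions $\vartheta_j(r)$, $j\in\ZZ$, such that
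\[
\theta_{j+n}=\theta_j+2\pi,\qquad p_{j+n}=p_j,\qquad \vartheta_j<\vartheta_{j+1},\qquad \vartheta_{j+n}=\vartheta_j+2\pi,
\]
and, for all small $r>0$,
\[
|\vartheta_j(r)-\theta_j|\le Cr^\mu,\qquad
|\omega_0(re^{i\theta})-p_j|\le Cr^\mu\quad\text{for }\vartheta_j(r)<\theta<\vartheta_{j+1}(r).
\]
The curves $\theta=\vartheta_j(r)$ are the \textit{sides}, and the numbers $\theta_{j+1}-\theta_j$ are the \textit{opening angles}.

A \textit{configuration} is a nondecreasing sequence $\varphi=(\varphi_j)$ with $\varphi_{j+n}=\varphi_j+2\pi$. Its \textit{sector sum} is
\begin{equation}\label{eq:P}
P(\varphi)=\frac1{4\pi}\sum_{j=1}^n(p_j-p_{j-1})e^{2i\varphi_j}.
\end{equation}
The corner is \textit{admissible} if $P((\theta_j))\ne0$.
\end{dfn}

\begin{rem}
Up to a constant factor, \eqref{eq:P} is the coefficient $C_2$ in the proof of \cite[Proposition~1]{RX26}, and admissibility agrees with the notion used there for one and two sectors. Since the jumps $p_j-p_{j-1}$ add up to zero, $P(\varphi)=0$ whenever all $\varphi_j$ are congruent modulo $\pi$.
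\end{rem}

We extend the $\vartheta_j$ as constants to large $r$ and enlarge $C$, so that the bounds in Definition~\ref{dfn:split} hold for all $r>0$. We use logarithmic polar coordinates about the moving tip,
\[
z=\Phi_t(0)+e^{-s+i\theta},\qquad (s,\theta)\in\RR^2,
\]
and write $\omega(t,s,\theta)$ for the vorticity in these coordinates. A \textit{particle} is a continuous lift $(s(t),\theta(t))$ of a trajectory other than the tip. Let $E_j^-$ be the set of particles with $\theta(0)\le\vartheta_j(e^{-s(0)})$, and $E_j^+$ the set of particles with $\theta(0)\ge\vartheta_j(e^{-s(0)})$. The particles on the $j$-th side belong to both sets.

For a configuration $\varphi$, let $\dev(t,s;\varphi)$ be the least $\delta\ge0$ such that, for every $j$ and every particle with $s(t)=s$,
\[
\theta(t)\le\varphi_j+\delta\ \text{ if the particle is in }E_j^-,\qquad
\theta(t)\ge\varphi_j-\delta\ \text{ if the particle is in }E_j^+.
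\]
In particular, the transported $j$-th side meets the circle of radius $e^{-s}$ only within angle $\dev(t,s;\varphi)$ of $\varphi_j$.

\begin{dfn}\label{dfn:collapse}
Let $k=(k_j)$ be nondecreasing integers with $k_{j+n}=k_j+2$, and let $\gamma>1$. A split corner \textit{collapses}, with indices $k$, scale $\sigma(t)>0$ and exponent $\gamma$, if there are $t_0,C>0$ and a locally Lipschitz function $\phi(t,s)$ such that, for $0<t\le t_0$,
\begin{gather}
\dev\big(t,s;\phi(t,s)+k\pi\big)+|\partial_s\phi(t,s)|\le C\big(\sigma(t)/s\big)^{\gamma}\qquad\text{for }s\ge\sigma(t),\label{eq:collapse}\\
|u(t,z)-u(t,\Phi_t(0))|\le C\sigma(t)\,|z-\Phi_t(0)|\qquad\text{for all }z.\label{eq:lip}
\end{gather}
\end{dfn}

Bounds on derivatives of Lipschitz functions are understood almost everywhere. Since $\gamma>1$, the limit $\phi(t,\infty)$ exists. Hence the transported $j$-th side has a tangent at the tip, with direction $\phi(t,\infty)+k_j\pi$, and the opening angles for $0<t\le t_0$ are $(k_{j+1}-k_j)\pi$.

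\subsection{Main Results}

\begin{thm}[Oblique corners collapse]\label{thm:oblique}
Let $\omega_0$ have an admissible split corner whose sides are tangent to two lines, and suppose that these lines are not perpendicular. Then the corner collapses with scale $T/t$ for some $T>0$, and each opening angle jumps to the nearest multiple of $\pi$.
\end{thm}

The case $n=2$, $p_1=1$, $p_2=0$ gives the conjectured behavior of patches. Cusp formation for $\alpha<\pi/2$ was first proved in \cite{EJo25}.

\begin{cor}\label{cor:patch}
Let $\omega_0=\mathbf 1_D$, where $D$ is bounded and, near $0$, is the region between two $C^{1,\mu}$ arcs meeting with interior angle $\alpha$. There is $t_0>0$ such that, for $0<t\le t_0$, the interior angle of $\Phi_t(D)$ at $\Phi_t(0)$ exists and equals
\[
0\ \text{ if }0<\alpha<\tfrac\pi2,\qquad
\pi\ \text{ if }\tfrac\pi2<\alpha<\tfrac{3\pi}2,\ \alpha\ne\pi,\qquad
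2\pi\ \text{ if }\tfrac{3\pi}2<\alpha<2\pi.
\]
\end{cor}

For a general split corner, consider the system
\begin{equation}\label{eq:model}
A'=P(\Theta),\qquad \tau\Theta_j'=\Im\big(Ae^{-2i\Theta_j}\big),\qquad A(0)=0,\quad\Theta_j(0)=\theta_j,
\end{equation}
for $\tau\ge0$. This is the model of \cite{EJ23}, written for several sectors. Since $A(\tau)/\tau$ is the mean of $P(\Theta)$ over $[0,\tau]$, Picard iteration gives a unique global solution, and $A/\tau$ and $\Theta_j'$ are bounded. All the $\Theta_j$ solve the same scalar equation, so $\Theta(\tau)$ is a configuration.

\begin{thm}\label{thm:split}
Let $\omega_0$ have a split corner. Suppose that there are $c>1$, $\phi_\infty\in\RR$ and integers $k_j$ such that
\begin{equation}\label{eq:limit}
A(\tau)\to\tfrac c2e^{2i\phi_\infty},\qquad\Theta_j(\tau)\to\phi_\infty+k_j\pi\qquad\text{as }\tau\to\infty.
\end{equation}
Then, for every exponent in $(1,c)$, the corner collapses with indices $k$ and scale $T/t$ for some $T>0$.
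\end{thm}

Both theorems, and the results of Section~\ref{sec:right}, rest on the following trapping estimate. It says that a corner which is nearly collapsed along one curve $s=\sigma(t)$, under a sufficiently strong and aligned strain, collapses at all smaller distances from the tip. The strain is
\begin{equation}\label{eq:a}
a(t,s)=-\frac{i}{2\pi}\int_{-\infty}^s\int_0^{2\pi}\omega(t,s',\theta')e^{2i\theta'}\,d\theta'ds'.
\end{equation}

\begin{prp}\label{prp:trap}
Let $\omega_0$ have a split corner, and let $\gamma>1$ and $\eta\in(0,1)$. There is $\eps=\eps(\omega_0,\gamma,\eta)>0$ with the following property. Let $\Lambda\in(0,1]$ and $\phi_*\in\RR$, let $k$ be as in Definition~\ref{dfn:collapse}, and let $\sigma$ be a positive $C^1$ function. Suppose that, for all small $t>0$,
\begin{gather}
\frac{\sigma}{2t}\le-\dot\sigma\le\frac{2(1-\eta)}{\gamma}\Lambda\sigma^2,\label{eq:H0}\\
\big|a(t,\sigma(t))-\Lambda\sigma(t)e^{2i\phi_*}\big|\le\eps\Lambda\sigma(t),\qquad
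\dev(t,\sigma(t);\phi_*+k\pi)\le\eps\Lambda.\label{eq:H1}
\end{gather}
Then the corner collapses with indices $k$, scale $\sigma$ and any exponent in $(1,\gamma)$.
\end{prp}

\subsection{Proof of Proposition~\ref{prp:trap}}
Throughout, $t$ is small, constants may depend on $\omega_0$, and
\[
\nu=\min(\mu,1)/8,\qquad \ell(\delta)=\log(2+1/\delta).
\]
We begin with a form of the velocity decomposition of \cite{KS14,Elg16} in which the remainder is kept explicit.

\begin{lem}\label{lem:velocity}
Every particle satisfies
\begin{equation}\label{eq:particle}
-\dot s+i\dot\theta=a(t,s)e^{-2i\theta}+R(t,s,\theta),
\end{equation}
where, with $\xi=e^{s-s'+i(\theta'-\theta)}$,
\begin{equation}\label{eq:R}
R(t,s,\theta)=\int_\RR\int_0^{2\pi}\mathcal R(\xi)\,\omega(t,s',\theta')\,d\theta'ds',\qquad
\mathcal R(\xi)=\frac i{2\pi}\Big(\frac{\xi}{1-\bar\xi}+\frac{\xi}{\bar\xi}\mathbf 1_{|\xi|>1}\Big).
\end{equation}
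Moreover, $|R|+|\partial_sa|\le C$ and $|a|\le C(1+\max(s,0))$.
\end{lem}

\begin{proof}
Place the tip at $0$ and put $\xi=\zeta/z$. Since $dA=|\zeta|^2d\theta'ds'$, formula \eqref{eq:euler} gives
\[
\frac{u(z)-u(0)}{z}=\frac i{2\pi}\iint\frac{\xi}{1-\bar\xi}\,\omega\,d\theta'ds',
\]
which is \eqref{eq:particle}. The kernel satisfies $2\pi|\mathcal R(\xi)|=\min(1,|\xi|)/|1-\xi|$, so it is integrable. The bounds follow because $\omega$ and its support are bounded.
\end{proof}

Thus $|\dot s|+|\dot\theta|\le C(1+|s|)$. A particle with $s(t)=s\ge0$ therefore has $s(0)\ge s/2-1$, and
\begin{equation}\label{eq:crude}
\dev(t,s;(\theta_j))\le C\big(e^{-2\nu s}+t(1+s)\big)\qquad\text{for }s\ge0.
\end{equation}

For a configuration $\varphi$, let $g_\varphi$ be the periodic step function equal to $p_j$ on $(\varphi_j,\varphi_{j+1})$. Let $R_\varphi(\theta)$ be given by \eqref{eq:R} with $g_\varphi(\theta')$ in place of $\omega$.

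\begin{lem}\label{lem:sector}
There are constants $C_1,C$ such that the following hold for every configuration $\varphi$.
\begin{enumerate}[(a)]
\item $|\partial_sa(t,s)-P(\varphi)|\le C_1\big(\dev(t,s;\varphi)+e^{-2\nu s}\big)$.
\item If $\min\big(1,\dev(t,s';\varphi)+e^{-2\nu s'}\big)\le\delta e^{|s-s'|/2}$ for all $s'\in\RR$, and $|\theta-\varphi_j|\le\delta$, then
\[
|R(t,s,\theta)-R_\varphi(\varphi_j)|\le C\delta\,\ell(\delta).
\]
\item If $g_\varphi$ is even about an angle $\beta$, then so is $\Im R_\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $d=\dev(t,s;\varphi)$. A particle at $(s,\theta)$ with $\varphi_j+d<\theta<\varphi_{j+1}-d$ belongs neither to $E_j^-$ nor to $E_{j+1}^+$. It therefore started in the $j$-th sector, and its vorticity is $p_j+O(e^{-2\nu s})$. Hence
\begin{equation}\label{eq:L1}
\int_0^{2\pi}|\omega(t,s,\theta)-g_\varphi(\theta)|\,d\theta\le C\min(1,d+e^{-2\nu s}).
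\end{equation}
Integrating sector by sector gives $-\frac i{2\pi}\int_0^{2\pi} g_\varphi e^{2i\theta}d\theta=P(\varphi)$, and (a) follows.

The difference in (b) is the integral of $\mathcal R$ against $F=\omega(t,s',\theta')-g_\varphi(\theta'-\theta+\varphi_j)$. This function is bounded, and $\int|F|\,d\theta'\le C\delta e^{|s-s'|/2}$ by \eqref{eq:L1}. For $|s-s'|\ge1$ we have $|\mathcal R|\le Ce^{-|s-s'|}$, so this region contributes at most $C\delta$. For $|s-s'|<1$ and $|\theta-\theta'|\le\pi$ we have $|\mathcal R|\le C/(|s-s'|+|\theta-\theta'|)$. There the integral in $\theta'$ is at most $C\log(1+\delta/|s-s'|)$, and integrating in $s'$ gives $C\delta\ell(\delta)$.

Finally, $\Im\mathcal R(\bar\xi)=\Im\mathcal R(\xi)$, which proves (c).
\end{proof}

The step function of a configuration $\phi+k\pi$ is constant on two half circles. By (c), $\Im R_{\phi+k\pi}$ takes the same value $\Omega_0$ at all the angles $\phi+k_j\pi$, and $\Omega_0$ does not depend on $\phi$. A collapsed configuration thus produces no strain, and its remainder turns all sides at the same rate. The proof uses both cancellations.

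\begin{proof}[Proof of Proposition~\ref{prp:trap}]
By \eqref{eq:H0}, $\sigma$ is strictly decreasing and $\sigma\ge1/(4t)$. For $s\ge\sigma(t)$, define $\phi(t,s)$ by solving, at fixed $s$,
\begin{equation}\label{eq:phi}
\partial_t\phi=\Im\big(a(t,s)e^{-2i\phi}\big)+\Omega_0,\qquad \phi=\phi_*\quad\text{when }\sigma(t)=s.
\end{equation}
Since $a$ is continuous, and Lipschitz in $s$, the function $\phi$ is locally Lipschitz. For $\lambda>0$ put
\[
\delta=\delta_1+\delta_2,\qquad
\delta_1=2\eps\Lambda\big(\sigma(t)/s\big)^{\gamma e^{-Kt}},\qquad
\delta_2=\lambda e^{(\nu+Kt)s},
\]
and consider the compact region
\[
\GG=\{(t,s):0<t\le t_0,\ s\ge\sigma(t),\ \delta_2\le\eps\}.
\]
The auxiliary term $\delta_2$ will be removed at the end. We choose $\eps$, then $K$, then $t_0$, all independently of $\lambda$. Constants $C$ may depend on $\eps$ and $\Lambda$, but not on $K$, $t_0$ or $\lambda$. If $t_0$ is small, then $Kt_0\le\nu$ and, on $\GG$,
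\begin{equation}\label{eq:slow}
e^{-2\nu s}\le\delta\le3\eps,\qquad |\partial_s\log\delta|\le\tfrac12,\qquad \ell(\delta)\le s,\qquad \partial_t\log\delta\ge-2(1-\eta)\Lambda\sigma.
\end{equation}

Along a particle in $\GG$ we have $|\dot s|\le Cs$. Hence, by \eqref{eq:H0},
\[
\frac d{dt}\log\delta_1\ge K\log\frac{2\eps\Lambda}{\delta_1}-C-2(1-\eta)\Lambda\sigma,\qquad
\frac d{dt}\log\delta_2\ge(K-C)s.
\]
For large $K$, particles can therefore enter $\GG$ only through the curve $s=\sigma(t)$, and
\begin{equation}\label{eq:deltadot}
\dot\delta\ge\Big(\frac K2\ell(\delta)-CK-2(1-\eta)\Lambda\sigma\Big)\delta.
\end{equation}

We claim that $\dev(t,s;\phi+k\pi)\le\delta$ on $\GG$. Suppose not. By compactness there is a first time $t'$ at which, for some $j$, a particle in $\GG$ has
\[
y:=\theta-\phi(t,s)-k_j\pi\ge\delta\quad\text{and lies in }E_j^-,
\]
or has $y\le-\delta$ and lies in $E_j^+$. The two cases are symmetric, and we treat the first. By \eqref{eq:H1}, no such particle is on the curve $s=\sigma(t')$, so it was in $\GG$ just before time $t'$. Consequently $y=\delta$ at time $t'$, and the claimed bound holds on $\GG\cap\{t\le t'\}$. Steps 1--3 take place in this set.

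\textit{Step 1: the strain.} Since $P(\phi+k\pi)=0$, Lemma~\ref{lem:sector}(a) gives $|\partial_sa|\le2C_1\delta$. For small $t_0$,
\[
\int_\sigma^s\delta\,ds'\le\frac{2\eps\Lambda\sigma}{\gamma e^{-Kt}-1}+\frac\eps\nu\le\Big(\frac4{\gamma-1}+1\Big)\eps\Lambda\sigma.
\]
Together with \eqref{eq:H1}, this yields
\begin{equation}\label{eq:strain}
|a-\Lambda\sigma e^{2i\phi_*}|\le C_2\eps\Lambda\sigma,
\end{equation}
where $C_2$ depends only on $\omega_0$ and $\gamma$. Thus $\partial_t\phi$ differs from $-\Lambda\sigma\sin2(\phi-\phi_*)$ by at most $C_2\eps\Lambda\sigma+|\Omega_0|$. When $\eps$ and then $t_0$ are small, the interval $|\phi-\phi_*|\le C_2\eps$ is invariant under \eqref{eq:phi}. We now fix $\eps=\eps(\omega_0,\gamma,\eta)$ so small that this holds and that
\begin{equation}\label{eq:contract}
2\Re(ae^{-2i\theta})\ge(2-\eta)\Lambda\sigma\qquad\text{whenever }|\theta-\phi|\le3\eps.
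\end{equation}

\textit{Step 2: the variation of $\phi$ with the scale.} For almost every $s$ we may differentiate \eqref{eq:phi}, obtaining
\[
\partial_t\partial_s\phi=-2\Re(ae^{-2i\phi})\,\partial_s\phi+\Im(e^{-2i\phi}\partial_sa).
\]
By \eqref{eq:slow} and \eqref{eq:contract}, $\partial_t(|\partial_s\phi|/\delta)\le2C_1$. On the curve $s=\sigma(t)$ we have $\delta\ge2\eps\Lambda$ and $|\partial_s\phi|=|\partial_t\phi|/|\dot\sigma|\le Ct$. Therefore
\begin{equation}\label{eq:phis}
|\partial_s\phi|\le Ct\delta.
\end{equation}

\textit{Step 3: the remainder.} Fix $(t,s)$ and let $\varphi=\phi(t,s)+k\pi$. If $(t,s')\in\GG$, then \eqref{eq:slow} and \eqref{eq:phis} give
\[
\dev(t,s';\varphi)+e^{-2\nu s'}\le2\delta(t,s')+|\phi(t,s')-\phi(t,s)|\le C\delta(t,s)e^{|s-s'|/2}.
\]
The values of $s'$ with $(t,s')\in\GG$ form an interval, and $\delta\ge\eps\Lambda$ at both of its endpoints. Outside this interval we therefore have $1\le C\delta(t,s)e^{|s-s'|/2}$. Lemma~\ref{lem:sector}(b) now gives
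\begin{equation}\label{eq:rem}
|\Im R(t,s,\theta)-\Omega_0|\le C\delta\ell(\delta)\qquad\text{for }|\theta-\phi-k_j\pi|\le\delta.
\end{equation}

\textit{Step 4: the contradiction.} Subtract \eqref{eq:phi} from the imaginary part of \eqref{eq:particle}. The function $\Im(ae^{-2i\theta})$ is $\pi$-periodic in $\theta$, with derivative $-2\Re(ae^{-2i\theta})$, and $|\dot s|\le C\sigma$ by \eqref{eq:strain}. By \eqref{eq:contract}--\eqref{eq:rem}, the upper left derivative of $y$ at $t'$ is at most
\[
\big(-(2-\eta)\Lambda\sigma+C\ell(\delta)+Ct\sigma\big)\delta.
\]
Take $K$ larger than twice the constant in this expression. Then take $t_0$ so small that $\eta\Lambda\sigma>CK+Ct\sigma$ for $t\le t_0$. By \eqref{eq:deltadot}, the upper left derivative of $y-\delta$ at $t'$ is negative. This is impossible, since $y<\delta$ just before $t'$ and $y=\delta$ at $t'$. The claim follows.

Finally, let $\lambda\to0$. The claim and \eqref{eq:phis} give \eqref{eq:collapse} with exponent $\gamma e^{-Kt_0}$, which is as close to $\gamma$ as we wish. Estimate \eqref{eq:strain} for $s\ge\sigma$, and Lemma~\ref{lem:velocity} for $s\le\sigma$, give $|a|+|R|\le C\sigma$. This is \eqref{eq:lip}.
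\end{proof}

\subsection{Proofs of Theorems~\ref{thm:oblique} and~\ref{thm:split}}
We first justify the model for bounded $\tau=ts$; compare \cite{EJo25}.

\begin{lem}\label{lem:model}
For each $T>0$,
\[
|t\,a(t,T/t)-A(T)|+\dev(t,T/t;\Theta(T))=O(\sqrt t)\qquad\text{as }t\to0.
\]
\end{lem}

\begin{proof}
Fix a small $t_1>0$. Constants may depend on $T$ but not on $t_1$. For $0\le\tau\le T$ set
\[
\mathcal E(\tau)=\sup\Big\{\frac{|a(t,s)-A(ts)/t|}{s+t_1^{-1/2}}:\ 0<t\le t_1,\ s\ge0,\ ts\le\tau\Big\}.
\]
This function is nondecreasing, and $\mathcal E\le C$ by Lemma~\ref{lem:velocity}.

Consider a particle that reaches a level $s\ge2$ at a time $t\le t_1$, with $ts\le T$. For $t'\le t$ we have $s/2\le s(t')\le2s$, and $\tau(t')=t's(t')$ satisfies $\dot\tau\ge s(t')/2$. By \eqref{eq:model} and \eqref{eq:particle}, the difference $y=\theta-\Theta_j(\tau)$ obeys
\[
|\dot y|\le Cs|y|+\big(s(t')+t_1^{-1/2}\big)\mathcal E(\tau(t'))+C.
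\]
For a particle in $E_j^\mp$ we have $\pm y(0)\le Ce^{-2\nu s}$. Gr\"onwall's inequality for the positive part of $\pm y$ gives
\begin{equation}\label{eq:devmodel}
\dev(t,s;\Theta(ts))\le C\Big(e^{-2\nu s}+\sqrt{t_1}+\int_0^{ts}\mathcal E\Big).
\end{equation}
This also holds for $0\le s\le2$, by \eqref{eq:crude}. Since $\partial_s(A(ts)/t)=P(\Theta(ts))$ and $a(t,0)=O(1)$, Lemma~\ref{lem:sector}(a) yields
\[
|a(t,s)-A(ts)/t|\le C+Cs\Big(\sqrt{t_1}+\int_0^{ts}\mathcal E\Big).
\]
Thus $\mathcal E(\tau)\le C\sqrt{t_1}+C\int_0^\tau\mathcal E$, and so $\mathcal E(T)\le C\sqrt{t_1}$. Now take $t=t_1$ and $s=T/t_1$ in the definition of $\mathcal E$ and in \eqref{eq:devmodel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
We may assume $k_1=0$. Let $1<\gamma<c$ and $\eta=1-\gamma/c$, and take $\eps$ from Proposition~\ref{prp:trap}. By \eqref{eq:model} and \eqref{eq:limit}, each difference $w=\Theta_j-\Theta_1-k_j\pi$ satisfies $\tau w'=-(c+o(1))w$. Since $c>1$, we have $w=o(1/\tau)$. Hence there is $T>c$ such that, with $\phi_*=\Theta_1(T)$ and $\Lambda=c/(2T)$,
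\[
|A(T)-\tfrac c2e^{2i\phi_*}|<\tfrac c2\eps,\qquad \max_j|\Theta_j(T)-\phi_*-k_j\pi|<\eps\Lambda.
\]
For $\sigma=T/t$, condition \eqref{eq:H0} holds by the choice of $\eta$, and \eqref{eq:H1} holds for small $t$ by Lemma~\ref{lem:model}. Proposition~\ref{prp:trap} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oblique}]
We verify \eqref{eq:limit}. For an acute patch, the long time behavior of the model was analyzed in \cite{EJo25}; we give a direct argument covering all cases.

Angles that are congruent modulo $\pi$ remain so under \eqref{eq:model}. Let $J$ and $-J$ be the sums of the jumps $p_j-p_{j-1}$ on the two lines. Admissibility means that $J\ne0$. After labeling the lines and rescaling $\tau$, we may assume $J=1$. Write the directions of the first and second line as $\beta-\alpha/2$ and $\beta+\alpha/2$, where $0<\alpha(\tau)<\pi$. Then $A'=-\frac i{2\pi}e^{2i\beta}\sin\alpha$. With $Ae^{-2i\beta}=b_1+ib_2$, system \eqref{eq:model} becomes
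\begin{align*}
\tau\alpha'&=-2b_1\sin\alpha,& \tau\beta'&=b_2\cos\alpha,\\
\tau b_1'&=2b_2^2\cos\alpha,& \tau b_2'&=-\frac\tau{2\pi}\sin\alpha-2b_1b_2\cos\alpha.
\end{align*}
It follows that $(b_2/\sin\alpha)'=-1/(2\pi)$, so that $b_2=-\frac\tau{2\pi}\sin\alpha$. Define $v$ by $\tanh v=\cos\alpha$, and put $\rho=\log\tau$. Then
\begin{equation}\label{eq:v}
\frac{dv}{d\rho}=2b_1,\qquad \frac{d^2v}{d\rho^2}=\frac{e^{2\rho}}{\pi^2}\,\frac{\sinh v}{\cosh^3v}.
\end{equation}

Suppose that $\alpha(0)<\pi/2$. At $\rho=-\infty$ we have $v>0$ and $dv/d\rho=0$. Thus $v$ is increasing and convex in $\rho$, and $dv/d\rho$ increases to a limit $c\in(0,\infty]$. The last expression in \eqref{eq:v} is comparable to $e^{2(\rho-v)}$. If $c\le1$, it would be bounded below by a positive constant for $\rho\ge0$, which would force $c=\infty$. Hence $c>1$. Then $e^{\rho-v}$ decays exponentially, and so $c<\infty$.

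We conclude that $\alpha\to0$ and $b_1\to c/2$. Moreover, $b_2=O(e^{\rho-v})$ is integrable at $\rho=+\infty$, so $\beta$ has a limit $\beta_\infty$. This is \eqref{eq:limit} with $\phi_\infty=\beta_\infty$.

If $\alpha(0)>\pi/2$, the same argument applies to $-v$. Now $\alpha\to\pi$ and $b_1\to-c/2$, and \eqref{eq:limit} holds with $\phi_\infty=\beta_\infty-\pi/2$. Each opening angle is congruent to $0$ or $\pm\alpha$ modulo $\pi$, so in both cases it tends to the multiple of $\pi$ nearest to its initial value. Theorem~\ref{thm:split} applies.
\end{proof}

\begin{rem}
The hypothesis of Theorem~\ref{thm:split} is open in $(\theta_j,p_j)$. Indeed, fix $1<\gamma<c$, a small $\eps$, and then a large $T$. At $\tau=T$, nearby solutions are within $\eps$ of the limits in \eqref{eq:limit}, and their differences $w$ satisfy $|w|\le\eps/T$. While they remain in a fixed small neighborhood of those limits, $|w|\le(\eps/T)(T/\tau)^\gamma$. Since $|A'|\le C\max|w|$, the total change of $A$ is $O(\eps)$, and the $\Theta_j$ stay within $O(\eps)$ of the attracting directions. The solutions therefore never leave that neighborhood, and they converge. Subdividing an acute sector and perturbing gives a nonempty open set of collapsing corners for every $n$.
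\end{rem}

\section{Right Angles}\label{sec:right}
In this section $\omega_0$ has a split corner with
\begin{equation}\label{eq:right}
n=2,\qquad p_1=1,\quad p_2=0,\qquad \theta_1=0,\quad \theta_2=\alpha\in\{\tfrac\pi2,\tfrac{3\pi}2\}.
\end{equation}
The solution of \eqref{eq:model} is then $A=\tau/(2\pi)$, $\Theta_j=\theta_j$. The first side lies along an attracting direction of the strain, and the second along a repelling direction. Writing $z=x_1+ix_2$, define
\begin{equation}\label{eq:kappa0}
\kappa_0=\lim_{s\to\infty}\Im a(0,s)=-\frac1{2\pi}\lim_{r\to0}\int_{|z|>r}\omega_0(z)\,\frac{x_1^2-x_2^2}{|z|^4}\,dA.
\end{equation}
The limit exists by Lemma~\ref{lem:sector}(a) and \eqref{eq:crude}, because $P((\theta_j))=1/(2\pi)$ is real.

\subsection{Main Results}

\begin{thm}[Right angles collapse generically]\label{thm:right}
Assume \eqref{eq:right} and $\kappa_0\ne0$. Then, for every exponent $\gamma>1$, the corner collapses with a scale $\sigma(t)\asymp t^{-1}\log(1/t)$. The opening angle jumps from $\alpha$ to $\alpha-\frac\pi2\sgn\kappa_0$.
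\end{thm}

The integral \eqref{eq:kappa0} vanishes when the patch is symmetric about the bisector of the corner. The next result includes the simplest such case.

\begin{thm}[Rectangles]\label{thm:rect}
Let $\omega_0$ be the indicator function of $(0,L_1)\times(0,L_2)$. The following hold for all sufficiently small $t>0$.
\begin{enumerate}[(i)]
\item If $L_1<L_2$, the patch has angle $0$ at the images of $(0,0)$ and $(L_1,L_2)$, and angle $\pi$ at the images of the other two vertices.
\item If $L_1=L_2$, the patch has angle $\pi$ at the images of all four vertices.
\end{enumerate}
\end{thm}

\begin{rem}
We do not classify all right angles with $\kappa_0=0$. Some condition is to be expected, in view of the rotating patches studied in \cite{HTZ26}. For the square, the proof shows that the change of angle takes place at distance $t^{(2\pi+o(1))/t}$ from the tip, so it would be very hard to observe numerically.
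\end{rem}

By Lemma~\ref{lem:sector}(c), $\Im R_{(\theta_j)}$ has the same value $\Omega$ at $0$ and at $\alpha$. For the rest of the paper we use the frame that rotates about the moving tip with angular velocity $\Omega$. Thus we replace $\theta$, $a$ and $R$ by $\theta-\Omega t$, $ae^{-2i\Omega t}$ and $R-i\Omega$, keeping the same letters. Formulas \eqref{eq:a}, \eqref{eq:particle} and \eqref{eq:crude} remain valid, as does Lemma~\ref{lem:sector} with $R_\varphi-i\Omega$ in place of $R_\varphi$. Let
\[
b(t,s)=\int_{s-1}^s\Im a(t,s')\,ds'.
\]
Both theorems are consequences of the following criterion.

\begin{prp}\label{prp:seed}
Assume \eqref{eq:right}. Suppose that there are $\kappa\ne0$ and an integer $m\ge0$ such that
\begin{equation}\label{eq:seed}
b(t,s)=\kappa t^m+O\big(t^{m+1}s^3+e^{-2\nu s}\big)
\end{equation}
uniformly for $s\ge1$ and small $t>0$. Then the conclusion of Theorem~\ref{thm:right} holds with $\kappa$ in place of $\kappa_0$.
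\end{prp}

\subsection{Proofs of the main results for right angles}
By \eqref{eq:a}, we can write
\[
b(t,s)=\int\omega H_s\,dA,\qquad H_s=-\frac{\cos2\theta}{2\pi r^2}\min\big(1,\max(s+\log r,0)\big),
\]
where $r$ is the distance to the tip. The function $H_s$ is Lipschitz, vanishes for $r\le e^{-s}$, and satisfies $|\nabla H_s|\le Cr^{-3}$. The velocity $V$ in the rotating frame is divergence free, so
\begin{equation}\label{eq:bt}
\partial_tb(t,s)=\int\omega\,V\cdot\nabla H_s\,dA.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:right}]
Lemma~\ref{lem:velocity} gives $|V|\le Cr(1+|\log r|)$, so $|\partial_tb|\le Cs^2$. By Lemma~\ref{lem:sector}(a), $b(0,s)=\kappa_0+O(e^{-2\nu s})$. Thus \eqref{eq:seed} holds with $m=0$ and $\kappa=\kappa_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
(i) The square $(0,L_1)^2$ contributes zero to \eqref{eq:kappa0}, by symmetry. On the rest of the rectangle $x_2>x_1$. Hence $\kappa_0>0$ at the origin, and likewise at the opposite vertex. Rotating either of the other two vertices into the position \eqref{eq:right} exchanges $L_1$ and $L_2$, so $\kappa_0<0$ there. Theorem~\ref{thm:right} applies.

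(ii) By scaling and symmetry, it suffices to treat the vertex $0$ of $Q=(0,1)^2$. We prove \eqref{eq:seed} with $m=1$ and $\kappa<0$. Symmetry gives $\Im a(0,s)=b(0,s)=0$.

In the coordinates $(s,\theta)$, a point where $\omega(t)\ne\omega_0$ lies within distance $Ct(1+|s|)$ of $\partial Q$. The length of $\partial Q$ per unit interval of $s$ is bounded. Hence
\[
\int_{s-1}^{s}\int_0^{2\pi}|\omega(t)-\omega_0|\,d\theta\,ds'\le Ct(1+|s|)\qquad\text{for all }s.
\]
It follows that $|a(t,s)-a(0,s)|\le Ct(1+s^2)$. Since the kernel in \eqref{eq:R} is integrable and decays exponentially, the displayed bound also holds for $R(t)-R(0)$. Inserting these bounds in \eqref{eq:bt}, we obtain
\[
|\partial_tb(t,s)-\partial_tb(0,s)|\le C\int_{-C}^s\int_0^{2\pi}\Big(s|\omega(t)-\omega_0|+\frac{|V(t)-V(0)|}{r}\Big)d\theta\,ds'\le Cts^3.
\]
By the divergence theorem, with $\mathbf n$ the outer normal,
\begin{equation}\label{eq:bsquare}
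b(t,s)=t\int_{\partial Q}H_s\,V(0)\cdot\mathbf n\,dl+O(t^2s^3).
\end{equation}

At $t=0$, formula \eqref{eq:euler} gives, for $0<x<1$,
\[
u_2(x,0)=\frac1{4\pi}\int_0^1\log\frac{x^2+y^2}{(1-x)^2+y^2}\,dy,\qquad
\partial_xu_2(x,0)=\frac{\pi-\arctan x-\arctan(1-x)}{2\pi}.
\]
Letting $s\to\infty$ in \eqref{eq:particle} along the first side shows that $\Omega=\partial_xu_2(0+,0)=3/8$. Put $f(x)=u_2(x,0)-u_2(0,0)-3x/8$. Then $f(x)=O(x^2)$, and
\[
2\pi f'(x)=\frac\pi4-\arctan\frac1{1-x+x^2}<0\qquad\text{for }0<x<1.
\]
Thus $f<0$ on $(0,1]$. By the symmetries of $Q$, we have $V_2=f(x_1)$ on both horizontal sides and $V_1=-f(x_2)$ on both vertical sides. The boundary integral in \eqref{eq:bsquare} therefore equals $\kappa+O(e^{-s})$, where
\[
\kappa=\frac1\pi\int_0^1f(x)\Big(\frac1{x^2}+\frac{1-x^2}{(1+x^2)^2}\Big)dx<0.
\]
By Proposition~\ref{prp:seed}, the angle jumps to $\pi$.
\end{proof}

It remains to prove Proposition~\ref{prp:seed}. We first construct the growing solution of the linearized problem. Let $Y(x)=\sum_{l\ge0}Y_lx^l$, where $Y_0=1/(m+1)$ and, for $l\ge1$,
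\[
(l+m+1)Y_l=\begin{cases}Y_{l-1},&l\text{ odd},\\ (1-1/l)Y_{l-1},&l\text{ even}.\end{cases}
\]
Let $Z(x)=1-\frac12\int_0^x\big(Y(x')-Y(-x')\big)dx'$. Then $Z$ is even, and comparison of coefficients gives
\begin{equation}\label{eq:Y}
xY'+(m+1)Y=xY+Z\qquad\text{on }\RR.
\end{equation}
The coefficients $Y_l$ are positive, $lY_l\le Y_{l-1}$, and $lY_l/Y_{l-1}\to1$. Hence, for $x\ge0$,
\begin{equation}\label{eq:Ybounds}
0<Y'(x)\le Y(x),\qquad |Y(-x)|,\,|Y'(-x)|\le Y(x),\qquad \lim_{x\to\infty}Y'(x)/Y(x)=1.
\end{equation}
For $t,s\ge0$ put $x=ts/\pi$ and
\begin{gather*}
h=t^{m+1}Y(x),\qquad a^0=\frac s{2\pi}+i\kappa t^mZ(x),\\
\varphi_1=\kappa t^{m+1}Y(-x),\qquad \varphi_2=\alpha-\kappa h,\qquad\varphi_{j+2}=\varphi_j+2\pi.
\end{gather*}
We use these functions only where $h\le1$ and $|\kappa|h\le1/10$. There $\varphi$ is a configuration, $|\varphi_j-\theta_j|\le|\kappa|h$, and $ts\le C\log(1/t)$. Since $|Z-1|\le xY$, we also have
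\begin{equation}\label{eq:a0}
2|a^0|\le\frac s\pi+C(1+sh).
\end{equation}

Write $e_j=\varphi_j-\theta_j$. Equation \eqref{eq:Y} and the definition of $Z$ give
\[
\partial_te_1=\Im a^0-\frac s\pi e_1,\qquad \partial_te_2=-\Im a^0+\frac s\pi e_2,\qquad \partial_sa^0=\frac{1+i(e_1+e_2)}{2\pi}.
\]
Because $e^{2i\alpha}=-1$, we have $P(\varphi)=(e^{2ie_1}+e^{2ie_2})/(4\pi)$. Taylor's formula yields
\begin{equation}\label{eq:residual}
\begin{gathered}
\partial_sa^0=P(\varphi)+O(h^2),\qquad \partial_s\varphi_j=O(th),\\
\partial_t\varphi_j=\Im(a^0e^{-2i\varphi_j})+O\big((1+s)h^2\big).
\end{gathered}
\end{equation}

The next lemma shows that the Euler solution follows this approximation until $h$ reaches a fixed size.

\begin{lem}\label{lem:linear}
Assume \eqref{eq:seed}. There are $h_0\in(0,1]$ with $|\kappa|h_0\le1/10$, and $t_1>0$, such that
\[
\dev(t,s;\varphi)\le\tfrac14|\kappa|h+Ce^{-\nu s/2}\qquad\text{on }\ \GG'=\{0\le t\le t_1,\ s\ge0,\ h\le h_0\}.
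\]
\end{lem}

\begin{proof}
Let $q=1/(4m+4)$. By \eqref{eq:Ybounds}, we can choose $L>0$ so that $G(x)=Y(x)^{1+q}e^{L\arctan x}$ satisfies
\begin{equation}\label{eq:G}
G'/G\ge1+q/2+\pi C_1\min(1,1/x)\qquad\text{for }x\ge0,
\end{equation}
where $C_1$ is the constant of Lemma~\ref{lem:sector}(a). For $\lambda>0$ put
\[
\delta=\delta_1+\delta_2,\qquad \delta_1=t^{m+5/4}G(x),\qquad \delta_2=e^{Kts}\big(Me^{-\nu s}+\lambda e^{\nu s}\big).
\]
Note that $h^{1+q}\le\delta_1\le e^{2L}h^{1+q}$. By \eqref{eq:crude}, we can fix $M\ge1$ so that $\dev(t,s;\varphi)<Me^{-\nu s}$ whenever $t=0$ or $s\le2$. We then choose $h_0$, $K$ and $t_1$ in this order, independently of $\lambda$. In particular, we require
\[
\delta_1\le\min(1,|\kappa|/4)\,h\ \text{ on }\GG',\qquad Kt_1\le\nu/2.
\]
Below, constants $C$ are independent of $h_0$, $K$, $t_1$ and $\lambda$, while $C'$ may depend on $h_0$.

It suffices to prove that $\dev(t,s;\varphi)\le\delta$ on $\GG'$, and then to let $\lambda\to0$. By \eqref{eq:crude}, the inequality is strict for large $s$. Also, $h$ increases along particles with $s\ge1$, so these cannot enter $\GG'$ through the curve $h=h_0$. If the inequality fails, then, as in the proof of Proposition~\ref{prp:trap}, there is a first time $t>0$ at which a particle of $E_j^\mp$ in $\GG'$ has $y:=\theta-\varphi_j=\pm\delta$. This particle has $s>2$, and $\dev\le\delta$ holds on $\GG'$ up to time $t$. We obtain a contradiction by showing that $|\dot y|<\dot\delta$ at this point.

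Lemma~\ref{lem:sector}(a) and \eqref{eq:residual} give, at all levels in $[0,s]$,
\begin{equation}\label{eq:as}
|\partial_s(a-a^0)|\le C_1\delta_1+C(h^2+\delta_2).
\end{equation}
Integrating from $0$, and using also $|a|+|a^0|\le Cs$, we find
\begin{equation}\label{eq:afull}
|a-a^0|\le C\min(s,\,1+sh+\delta_2).
\end{equation}

The imaginary part satisfies a better bound. Let $s_*=\min(s,\log^2t)$. By \eqref{eq:seed} and $|Z-1|\le xY$, the mean of $\Im(a-a^0)$ over $[s_*-1,s_*]$ is $O(t^{m+1/2}+\delta_2(t,s))$. The integral of $\delta_2$ over $[s_*-1,s]$ obeys the same bound, because $e^{-(\nu/2)\log^2t}$ is smaller than any power of $t$. Integrating \eqref{eq:as} from a point of $[s_*-1,s_*]$ at which the mean is attained gives
\begin{equation}\label{eq:aim}
|\Im(a-a^0)|\le C_1\int_0^s\delta_1\,ds'+C\big(t^{m+1/2}+sh^2+\delta_2\big).
\end{equation}

Next, apply Lemma~\ref{lem:sector}(b) to the configuration $(\theta_j)$, with $C(h/h_0+\delta_2)$ in place of $\delta$. Its hypothesis holds at the levels $s'$ in $\GG'$, since the $s$-derivatives of $\log h$ and $\log\delta_2$ are at most $1/2$ in absolute value. It holds at the other levels because $\delta_2\ge1$ at $s'=0$ and $h/h_0=1$ at the other endpoint. Moreover, $\ell(h)\le C\log(1/t)$ and $\ell(\delta_2)\le Cs$. In the rotating frame we therefore get
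\begin{equation}\label{eq:Rright}
|\Im R|\le C'h\log(1/t)+Cs\delta_2.
\end{equation}

By \eqref{eq:particle} and \eqref{eq:residual}, and since $e^{2i\theta_j}=\pm1$,
\[
|\dot y|\le2|a^0|\delta+|\Im(a-a^0)|+2|a-a^0|\,|\theta-\theta_j|+|\Im R|+C(sh^2+tsh).
\]
Here $|\theta-\theta_j|\le Ch+\delta_2$. Inserting \eqref{eq:a0} and \eqref{eq:afull}--\eqref{eq:Rright}, we arrive at
\begin{equation}\label{eq:ydot}
|\dot y|\le\frac s\pi\delta_1+C_1\int_0^s\delta_1\,ds'+C\big(sh^2+t^{m+1/2}+s\delta_2\big)+C'h\log(1/t).
\end{equation}

On the other hand, $G'\ge G$ implies $\int_0^s\delta_1\,ds'\le s\min(1,1/x)\,\delta_1$. We also have
\[
\partial_t\delta_1=\Big(\frac{m+5/4}{t}+\frac s\pi\frac{G'}{G}\Big)\delta_1,\qquad |\dot s\,\partial_s\delta_1|\le Cts\,\delta_1\le Ch\log(1/t).
\]
Thus \eqref{eq:G} gives
\begin{equation}\label{eq:ddot}
\dot\delta\ge\frac s\pi\delta_1+C_1\int_0^s\delta_1\,ds'+\Big(\frac1t+\frac{qs}{2\pi}\Big)h^{1+q}-Ch\log(1/t)+(K-C)s\delta_2.
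\end{equation}
Choose $h_0$ so small that $\frac{qs}{2\pi}h^{1+q}$ dominates the term $Csh^2$ in \eqref{eq:ydot}. Choose $K$ so large that the last term of \eqref{eq:ddot} dominates $Cs\delta_2$. Finally, $h\ge t^{m+1}/(m+1)$ implies
\[
t^{-3/4}h+t^{m+1/4}\le Ch^{1+q}/t.
\]
For small $t_1$, the term $h^{1+q}/t$ therefore strictly dominates the remaining errors $Ct^{m+1/2}$ and $C'h\log(1/t)$. Hence $|\dot y|<\dot\delta$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:seed}]
Fix $\gamma>1$, and take $\eps$ from Proposition~\ref{prp:trap} with $\eta=1/2$. For small $t$, define $x_*(t)>0$ by $t^{m+1}Y(x_*)=h_0$. By \eqref{eq:Ybounds},
\begin{equation}\label{eq:xstar}
x_*\sim(m+1)\log(1/t),\qquad t\dot x_*\to-(m+1)\qquad\text{as }t\to0.
\end{equation}
Put $X=ts/\pi-x_*(t)$. On the curve $X=0$, Lemma~\ref{lem:linear} gives $\dev(t,s;\varphi)\le|\kappa|h_0/2$ for small $t$. Let
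\[
I_1=\{\theta:|\theta|\le2|\kappa|h_0\},\qquad I_2=\{\theta:|\theta-\alpha+\kappa h_0|\le|\kappa|h_0/2\}.
\]
On this curve, for $j=1,2$, particles of $E_j^-$ satisfy $\theta\le\max I_j$ and particles of $E_j^+$ satisfy $\theta\ge\min I_j$.

Let $\Psi_X$ be the flow of the scalar equation $d\theta/dX=-\frac12\sin2\theta$. It attracts $I_1$ to $0$ and $I_2$ to $\alpha-\frac\pi2\sgn\kappa$. Define $k_1=0$, $k_2\pi=\alpha-\frac\pi2\sgn\kappa$ and $k_{j+2}=k_j+2$. Fix $N$ so large that $\Psi_N(I_j)$ lies within $\eps/(4\pi)$ of $k_j\pi$ for $j=1,2$.

We claim that particles follow $\Psi$ across the strip $0\le X\le N$. By Lemmas~\ref{lem:sector}(a) and~\ref{lem:linear},
\[
\Big|\partial_sa-\frac1{2\pi}\Big|\le C(h+e^{-\nu s/2})\qquad\text{on }\GG'.
\]
Also $\int_0^xY\le CY(x)$ by \eqref{eq:Ybounds}, and $\partial_sa$ is bounded everywhere. In the strip we therefore have
\begin{equation}\label{eq:astrip}
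\Big|a-\frac s{2\pi}\Big|\le\frac{C(1+N)}t=o(s)\qquad\text{as }t\to0,
\end{equation}
because $ts\ge\pi x_*\to\infty$. By \eqref{eq:particle} and \eqref{eq:xstar}, particles in the strip satisfy
\[
\dot X=\frac s\pi(1+o(1)),\qquad \frac{d\theta}{dX}=-\frac12\sin2\theta+o(1),
\]
uniformly. Along each particle, $X\to-\infty$ as $t\to0$. Hence a particle with $X=N$ at a small time $t$ had $X=0$ at an earlier time $t'$, and $\theta(t)=\Psi_N(\theta(t'))+o(1)$. This proves the claim.

Let $\sigma(t)=\pi(x_*(t)+N)/t$. Since $\Psi_N$ is increasing, we obtain
\[
\dev(t,\sigma(t);k\pi)\le\frac{\eps}{4\pi}+o(1).
\]
Together with \eqref{eq:astrip}, this gives \eqref{eq:H1} with $\Lambda=1/(2\pi)$ and $\phi_*=0$. It does so also in the nonrotating frame, since the two frames differ by the angle $\Omega t=o(1)$. Finally, \eqref{eq:xstar} gives $-\dot\sigma=(1+o(1))\sigma/t=o(\sigma^2)$, which implies \eqref{eq:H0}. Proposition~\ref{prp:trap} applies, and $\gamma>1$ was arbitrary.
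\end{proof}

\end{document}
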